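\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand\e{\mathrm{e}}
\newcommand\I{\mathrm{i}}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}
\newcommand\eps{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title[The threshold for absolutely continuous spectrum]{Coulomb decay is the threshold for absolutely continuous spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35J10, 35P25, 81Q10.}

\begin{abstract}
We determine, up to a logarithm, how fast a real potential must decay for $-\Delta+V$ to retain absolutely continuous spectrum in dimension $d\geq 2$. If $A=\limsup_{|x|\to\infty}|x||V(x)|$ is finite, then the spectrum above $A^2$ is purely absolutely continuous. On the other hand, an explicit planar construction yields, in dimensions two, three and higher, a potential of size $|x|^{-1}(\log|x|)^{1+\delta}$ with no absolutely continuous spectrum at all.
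\end{abstract}

\maketitle

\section{Introduction}

Let $H_V=-\Delta+V$ be a Schr\"odinger operator on $L^2(\R^d)$ whose potential is bounded and tends to zero at infinity. B\"ogli and Cuenin \cite{BC} disproved the Laptev--Safronov conjecture \cite{LS} with a complex potential of size $\eps$ that lives on a tube of length $\eps^{-1}$ and creates the eigenvalue $1+\I\eps$. Its real relatives, due to von Neumann--Wigner \cite{NW}, Ionescu--Jerison \cite{IJ} and Frank--Simon \cite{FS}, are $\mathcal O(|x|^{-1})$ and create an embedded eigenvalue. All these potentials have Coulomb strength, in that amplitude times length is of order one, and each is tuned to a single energy. They leave open what a long-range potential can do to a whole interval of energies. For real $V$, which we assume from now on, this is the question of the stability of the absolutely continuous spectrum.

Suppose that $|V(x)|\lesssim\langle x\rangle^{-\rho}$. For $\rho>1$ the positive spectrum is purely absolutely continuous \cite{Ag}. Slower decay is admissible if the derivatives of $V$ decay faster than $V$, see e.g.\ \cite{La}. In one dimension no such assumption is needed: $\sigma_{\rm ac}(H_V)=[0,\infty)$ whenever $\rho>1/2$, by Christ--Kiselev \cite{CK} and Remling \cite{Re}, and even for $V\in L^2$, by Deift--Killip \cite{DK}. Simon \cite{Si} conjectured that in higher dimensions the condition $\int V^2\langle x\rangle^{1-d}\rd x<\infty$ suffices, so that the threshold would again be $\rho=1/2$; see \cite{De} for a survey. Becker and Yang \cite{BY} recently disproved this conjecture. It remains to find the true threshold. We show that it is $\rho=1$ in every dimension $d\geq 2$. For $\delta>0$ let
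\begin{align*}
\Omega_\delta(r):=(1+r)^{-1}\big(\log(2+r)\big)^{1+\delta}.
\end{align*}

\begin{theorem}\label{thm neg}
Let $d\geq 2$ and $\delta>0$. There is a real $V\in C^\infty(\R^d)$ with $|V(x)|\leq\delta\,\Omega_\delta(|x|)$ such that $\sigma_{\rm ac}(H_V)=\emptyset$.
\end{theorem}

The essential spectrum of this operator is still $[0,\infty)$. The potential belongs to $L^q$ for every $q>d$, exactly like the von Neumann--Wigner potential that suggested the range of the Laptev--Safronov conjecture. The construction is two-dimensional, and higher dimensions follow by rotating it about an axis.

The logarithm in Theorem \ref{thm neg} cannot be dropped. Kato \cite{Ka59} proved that $H_V$ has no eigenvalues larger than $A^2$, where
\begin{align}\label{def A}
A:=\limsup_{|x|\to\infty}|x||V(x)|.
\end{align}
Our second result excludes all singular spectrum above the same energy.

\begin{theorem}\label{thm pos}
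Let $d\geq1$, and let $V\in L^\infty(\R^d)$ be real with $A<\infty$. Then the spectrum of $H_V$ in $(A^2,\infty)$ is purely absolutely continuous, and $[A^2,\infty)\subset\sigma_{\rm ac}(H_V)$.
\end{theorem}

In particular, the positive spectrum is purely absolutely continuous whenever $V=o(|x|^{-1})$. For $d=1$, absence of singular continuous spectrum under Coulomb decay is due to Kiselev \cite{Ki}. For $d\geq2$ we know of no earlier theorem that yields absolutely continuous spectrum beyond the short-range class from the size of $V$ alone. We do not settle what happens in the logarithmic gap between the two theorems, or at energies below $A^2$.

Let us explain where the proofs come from. Theorem \ref{thm neg} rests on a mirror that reflects all energies in a given interval, although it is barely stronger than the Coulomb potential. We place a von Neumann--Wigner potential \emph{across} the direction of propagation. A potential of size $\mu/w$ then confines a wave of transverse wave number $\mu$ to a width $w$, whatever its total energy $k^2$. In optics this is a Bragg waveguide \cite{YY}. We keep $\mu$ fixed and let $w$ grow slightly more slowly than $|x|$. At the same time we aim the grating at a point at a huge distance $R$. At distance $s$ from that point the transverse wave number has become $\mu R/s$, and when this reaches $k$ the wave turns back. The compression multiplies the potential by a factor of order $\mu^{-2}$. This factor is independent of $R$, so a spare power of $\log R$ absorbs it.

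The formula for the transverse mode is the ansatz of \cite{NW,FS}, and its correction term is that of adiabatic theory \cite{Ka50}. Slowly widening waveguides were used by Yafaev \cite{Ya79} to produce additional scattering channels. Successive barriers as a means of removing absolutely continuous spectrum go back to Simon and Spencer \cite{SS}.

For Theorem \ref{thm pos} we show that solutions of the wave equation with potential $V$ concentrate near the light cone at a polynomial rate. The multiplier is Morawetz's scaling field \cite{Mo}, weighted in the manner of Alinhac \cite{Al}. It requires no derivatives of $V$.

\medskip
\noindent\textbf{Organization of the paper.}
Section \ref{sec counter} deduces Theorem \ref{thm neg} from the existence of a mirror, which is built in Section \ref{sec mirror}. Section \ref{sec prop} is independent of these and contains the proof of Theorem \ref{thm pos}.

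\medskip
\noindent\textbf{Notation.}
We write $X\lesssim Y$ for $X\leq CY$ and $X\asymp Y$ for $X\lesssim Y\lesssim X$. Subscripts indicate parameters on which $C$ may depend. We put $r=|x|$, $\langle x\rangle=(1+r^2)^{1/2}$ and $B_\rho=\{r<\rho\}$. The symbol $\|\cdot\|$ denotes the $L^2$ norm or the operator norm, and $\|\cdot\|_{\HS}$ the Hilbert--Schmidt norm. Inner products are linear in the second entry.

\section{The counterexample}\label{sec counter}

In this section $|V|\leq1$, the function $\psi\in L^2(\R^d)$ is compactly supported with $\|\psi\|=1$, and $u_z:=(H_V-z)^{-1}\psi$. All constants are uniform in $V$ and $\psi$. We start from a classical fact, cf.\ \cite[Sect.~6.1]{Ya92}.

\begin{lemma}\label{lem weak}
If $T$ is a Hilbert--Schmidt operator from $L^2(\R^d)$ to a Hilbert space, then $Tu_{E+\I0}:=\lim_{\eta\downarrow0}Tu_{E+\I\eta}$ exists for almost every $E$, and
\begin{align*}
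|\{E:\|Tu_{E+\I0}\|>\lambda\}|\lesssim\|T\|_{\HS}/\lambda\qquad(\lambda>0).
\end{align*}
\end{lemma}

\begin{proof}
The function $Tu_z$ is the Cauchy transform of the vector measure $I\mapsto T\one_I(H_V)\psi$. For any partition of $\R$,
\begin{align*}
\sum_I\|T\one_I(H_V)\psi\|\leq\sum_I\|T\one_I(H_V)\|_{\HS}\|\one_I(H_V)\psi\|\leq\|T\|_{\HS}.
\end{align*}
Both claims now follow from the weak type $(1,1)$ theory of the Hilbert transform, which holds for measures with values in a Hilbert space \cite[Ch.~II, \S5]{St}.
\end{proof}

For bounded $I$ the operator $\one_{B_\rho}\one_I(H_V)$ is Hilbert--Schmidt, uniformly in $V$, because the kernel of $\e^{-H_V}$ is at most $\e$ times that of $\e^{\Delta}$. Hence $u_{E+\I\eta}$ has a limit $u_E$ in $L^2_{\rm loc}$ for almost every $E$, and
\begin{align}\label{tight}
|\{0<E\leq E_0:\|u_E\|_{L^2(B_\rho)}>\lambda\}|\lesssim_{\rho,E_0}1/\lambda .
\end{align}
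The limit solves $(H_V-E)u_E=\psi$. The absolutely continuous part of the spectral measure of $\psi$ has density $\pi^{-1}\im\langle\psi,u_E\rangle$.

We will test $u_E$ against errors that depend on the energy. Let $K\subset(0,\infty)$ be a compact interval and $e=(e_k)_{k\in K}$ a family in $L^2(\R^d)$. Define
\begin{align*}
\|e\|_*:=\inf\{\|T\|_{\HS}:\ |\langle e_k,g\rangle|\leq\|Tg\|\text{ for all }k\in K,\ g\in L^2(\R^d)\}.
\end{align*}
If the $e_k$ are compactly supported, Lemma \ref{lem weak} shows that
\begin{align}\label{test}
|\langle e_k,u_{k^2}\rangle|\leq\lambda\quad\text{for $k\in K$ and $k^2$ outside a set of measure }\lesssim\|e\|_*/\lambda .
\end{align}

\begin{lemma}\label{lem norm}
The quantity $\|\cdot\|_*$ satisfies the triangle inequality. Moreover, let $J$ be an interval of length at least one, $\tau,\tau':\R^d\to J$ measurable, $e\in L^2(\R^d)$ and $\sup_{k\in K}\|g_k\|_{H^1(J)}\leq M$. Then
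\begin{align*}
\|(g_k\circ\tau)e\|_*\lesssim M\|e\|,\qquad
\|(g_k\circ\tau-g_k\circ\tau')e\|_*\leq M\|e\|\sup|\tau-\tau'|^{1/2}.
\end{align*}
\end{lemma}

\begin{proof}
Let $T_1,T_2$ be admissible for two families, with Hilbert--Schmidt norms $n_1,n_2>0$. Then $(n_1+n_2)^{1/2}(n_1^{-1/2}T_1\oplus n_2^{-1/2}T_2)$ is admissible for their sum and has norm $n_1+n_2$.

An orthonormal basis $(\varphi_n)$ of $H^1(J)$ satisfies $\sum_n|\varphi_n(t)|^2\lesssim1$ and $\sum_n|\varphi_n(t)-\varphi_n(t')|^2\leq|t-t'|$. So the map $L:g\mapsto(g\circ\tau)e$ from $H^1(J)$ to $L^2$ has $\|L\|_{\HS}\lesssim\|e\|$, and $T=ML^*$ is admissible. The second bound follows in the same way.
\end{proof}

The next proposition provides the mirror. It says that each spherical harmonic of bounded degree is carried by a real standing wave that does not extend to infinity.

\begin{prop}\label{prop mirror}
Let $d\geq2$, $\delta,\eps>0$, $\rho\geq2$, $N\in\N$, and let $K\subset(0,\infty)$ be a compact interval. There exist a real $W\in C_0^\infty(\R^d)$, vanishing on $B_{\rho+1}$ and satisfying $|W(x)|\leq\eps\,\Omega_\delta(r)$, and a real orthonormal basis $\{Y\}$ of the spherical harmonics of degree at most $N$, with the following property. For each $Y$ and $k\in K$ there is a real $\Psi_{Y,k}\in C^\infty(\R^d\setminus\{0\})$, vanishing outside a fixed ball, such that:
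\begin{enumerate}
\item[(i)] for $r<\rho+1$ we have $\Psi_{Y,k}=r^{-\frac{d-1}2}F(r)Y(x/r)$, where $F=F_{Y,k}$ satisfies $F(\rho)^2+F'(\rho)^2=1$;
\item[(ii)] the error $e_{Y,k}:=(-\Delta+W-k^2)\Psi_{Y,k}$ vanishes for $0<r<\rho+1$, and $\|e_Y\|_*\leq\eps$.
\end{enumerate}
\end{prop}

\subsection{Proof of Theorem \ref{thm neg}}
We take $V=\sum_{j\geq2}W_j$, where $W_j$ comes from Proposition \ref{prop mirror} with $K=[1/j,j]$ and parameters $\rho_j,N_j,\eps_j$ to be chosen. Pick $\rho=\rho_j\geq j$ so large that the potentials and the functions $\Psi$ of all earlier steps vanish for $r\geq\rho-1$. The $W_j$ then have disjoint supports. We take $\eps_j\leq\delta$ so small that $|W_j|\leq 1$.

Let $\psi$ be supported in $B_{\rho-1}$ and $E=k^2$, $k\in K$. For $Y$ in a real orthonormal basis of spherical harmonics, put $u_Y(r)=r^{\frac{d-1}2}\int_{\mathbb S^{d-1}}u_E(r\omega)Y(\omega)\rd\omega$. Green's formula on $B_\rho$ gives
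\begin{align}\label{flux}
\im\langle\psi,u_E\rangle=\sum_Y\im\big(\overline{u_Y(\rho)}\,u_Y'(\rho)\big).
\end{align}
In the shell $|r-\rho|<1$ we have $-\Delta u_E=Eu_E$. By \eqref{tight} and interior regularity there is a constant $C_j$, depending only on $d$, $j$ and $\rho$, such that
\begin{align*}
\sum_Y(1+\deg Y)^2\big(|u_Y(\rho)|^2+|u_Y'(\rho)|^2\big)\leq C_j
\end{align*}
outside a set of energies of measure $1/j$. Choose $N_j$ with $C_j/N_j^2\leq1/j$. The degrees above $N_j$ then contribute at most $1/j$ to \eqref{flux}.

For the remaining degrees we use the basis of Proposition \ref{prop mirror}. In $\{r>\rho\}$ we have $V=W_j$ on the support of $\Psi_{Y,k}$, so Green's formula there gives
\begin{align*}
\langle e_{Y,k},u_E\rangle=F'(\rho)u_Y(\rho)-F(\rho)u_Y'(\rho).
\end{align*}
The expression $\im(\overline{u_Y}u_Y')$ is invariant under real rotations of the vector $(u_Y,u_Y')$, and $(F(\rho),F'(\rho))$ is a real unit vector. Therefore
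\begin{align*}
\big|\im\big(\overline{u_Y(\rho)}\,u_Y'(\rho)\big)\big|\leq C_j^{1/2}|\langle e_{Y,k},u_E\rangle|.
\end{align*}
By \eqref{test} we can choose $\eps_j$ so small that these finitely many terms add up to at most $1/j$, outside a further set of measure $1/j$. None of our choices depends on $\psi$ or on the later mirrors.

For every compactly supported unit vector $\psi$ and all large $j$ we have shown that
\begin{align*}
|\{E\in[j^{-2},j^2]:\im\langle\psi,u_E\rangle>2/j\}|\leq2/j.
\end{align*}
So the spectral measure of $\psi$ is singular on $(0,\infty)$. Such vectors span a dense subspace, and the negative spectrum is discrete. \qed

\section{Construction of the mirror}\label{sec mirror}

We may assume $0<\eps<1/10$. It suffices to prove Proposition \ref{prop mirror} with $\|e_Y\|_*\leq C\eps^{1/2}$ and $F(\rho)^2+F'(\rho)^2\geq1/C$, where $C$ is independent of $\eps$. Indeed, one can then normalize $\Psi_{Y,k}$ and decrease $\eps$. In this section $C$ always stands for a constant independent of $\eps$, while the constants in $\lesssim$ may depend on $\eps$. Both may depend on $d,\delta,\rho,N,K$.

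\subsection{The transverse mode}
Let $a(z)=c_1\exp(-c_2/(1-z^2))$ for $|z|<1$ and $a(z)=0$ otherwise. We choose $c_1,c_2>0$ so that $\int a^2=2$ and $\int a\geq2-\eps$, which is possible with $c_2$ small. For $\mu,w>0$ and $y\in\R$ put
\begin{gather*}
z=\frac1w\Big(y+\frac{\sin2\mu y}{2\mu}\Big),\qquad
\phi_w(y)=\frac{\cos\mu y}{w^{1/2}}\,a(z),\qquad
\chi_w(y)=\frac{y\sin\mu y}{4\mu w^{3/2}}\,a(z),\\
v_w(y)=-\frac{4\mu\sin2\mu y}{w}\,\frac{a'(z)}{a(z)}+\frac{4\cos^4\mu y}{w^2}\,\frac{a''(z)}{a(z)},
\end{gather*}
with $v_w=0$ for $|z|\geq1$. The potential $v_w$ is unbounded. For $M\geq1$ we let $v_{w,M}$ be equal to $v_w$ where $|a'(z)|+|a''(z)|\leq Ma(z)$, and zero elsewhere.

\begin{lemma}\label{lem mode}
The above functions are supported in $|y|\leq2w$, and $\|\phi_w\|=1$. They satisfy
\begin{align}\label{mode eq}
(-\partial_y^2+v_w-\mu^2)\phi_w=0,\qquad(-\partial_y^2+v_w-\mu^2)\chi_w=\partial_w\phi_w .
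\end{align}
For all $n\geq 0$, uniformly in $\mu,w,M$,
\begin{gather}
\|\partial_w^n\phi_w\|+\mu\|\partial_w^n\chi_w\|\lesssim_nw^{-n},\qquad|v_{w,M}|\lesssim M(\mu w^{-1}+w^{-2}),\label{mode bd}\\
\|(v_w-v_{w,M})\phi_w\|+\mu\|(v_w-v_{w,M})\chi_w\|\lesssim_nM^{-n}(\mu w^{-1}+w^{-2}).\label{trunc}
\end{gather}
If $\mu w=\eps$, then the supports lie in the interval $|y|<(1+\eps)w/2$, and $\phi_w$ is within $L^2$ distance $(2\eps)^{1/2}$ of the normalized indicator function of this interval.
\end{lemma}

\begin{proof}
Write $\mathsf c=\cos\mu y$ and $\mathsf s=\sin\mu y$. We have $|z|\geq|y|/(2w)$ and $\partial_yz=2\mathsf c^2/w$, which gives the support and the norm. The function $p(y)=a(z)$ satisfies
\begin{align*}
p'=2\mathsf c^2a'(z)/w,\qquad p''-v_wp=4\mu\mathsf s\mathsf c\,a'(z)/w.
\end{align*}
With $D=\partial_y^2+\mu^2-v_w$ and $\mu wz=\mu y+\mathsf s\mathsf c$ it follows that
\begin{align*}
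D(\mathsf cp)&=-2\mu\mathsf sp'+\mathsf c(p''-v_wp)=0,\\
D(y\mathsf sp)&=2\mu\mathsf cp+2(\mathsf s+\mu y\mathsf c)p'+y\mathsf s(p''-v_wp)=4\mu\mathsf c\big(\tfrac12a(z)+za'(z)\big).
\end{align*}
Since $\partial_w\phi_w=-w^{-3/2}\mathsf c(\frac12a+za')$, this is \eqref{mode eq}.

The bounds \eqref{mode bd} are immediate from $w\partial_wz=-z$. Next, $|a'|+|a''|\lesssim(1-z^2)^{-4}a$. So $v_w\neq v_{w,M}$ forces $1-z^2\lesssim M^{-1/4}$, and there $|a'|+|a''|\lesssim_nM^{-n}$. This gives \eqref{trunc}.

Finally, let $\mu w=\eps$. For $|y|\leq w$ we have $w\partial_yz\geq2(1-\eps^2)$, which gives the claim on the supports. Moreover,
\begin{align*}
\int\phi_w\rd y\geq w^{-1/2}\int\mathsf c^2a(z)\rd y\geq(1-\eps/2)w^{1/2}.
\end{align*}
Hence the inner product of $\phi_w$ with the normalized indicator function is at least $1-\eps$.
\end{proof}

Thus $\phi_w$ is nearly flat when $\mu w=\eps$, and it oscillates many times when $\mu w$ is large. This is what allows one waveguide to capture a spherical wave and later to reflect it.

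\subsection{One waveguide}
Let $\gamma=\delta/3$ and $b(r)=r(\log r)^{-1-\gamma}$. There are two large parameters: first $r_1$, and then $R$, which is chosen depending on $r_1$. Implicit constants are independent of both unless indicated. Put
\begin{align*}
\ell=b(r_1)^{1/2},\qquad\mu=\frac\eps\ell,\qquad\theta=\frac{(1+\eps)\ell}{2r_1}.
\end{align*}
The guide has a longitudinal coordinate $t\in[0,R)$ and a transverse coordinate $y$. We abbreviate
\begin{align*}
\bar t=r_1+t,\qquad s=R-t,\qquad\kappa=R^2/s^2 .
\end{align*}
Fix a smooth nondecreasing function $\varsigma$ with $\varsigma=1$ on $[1,8]$, $\varsigma(\xi)\leq\xi/8$ for $\xi\geq8$, and $\varsigma(\xi)=\xi/16$ for $\xi\geq32$. The width of the guide is
\begin{align*}
w(t)=\ell\,\varsigma\big(b(\bar t)/b(r_1)\big).
\end{align*}
Then $w\asymp b(\bar t)/\ell$, and
\begin{align}\label{w bd}
|w^{(n)}|\lesssim_nw\,\bar t^{-n},\qquad\mu w^{-1}+w^{-2}\lesssim b(\bar t)^{-1},\qquad w/\mu\lesssim b(\bar t).
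\end{align}
The functions of Lemma \ref{lem mode} with $w=w(t)$ are supported in
\begin{align}\label{contain}
|y|<\theta\bar t .
\end{align}
For $b(\bar t)\leq8b(r_1)$ this follows from the last part of that lemma. Otherwise it follows from $2w\leq\ell\bar t/(4r_1)$.

For $k\in K=[k_-,k_+]$ let $f=f_k$ be the real solution of
\begin{align}\label{bessel}
f''+Qf=0,\qquad Q=k^2-\mu^2\kappa=k^2-(\mu R)^2/s^2,
\end{align}
that vanishes as $s\to0$, normalized by $f(0)^2+f'(0)^2=1$. Primes denote derivatives in $t$, and $f$ is $s^{1/2}$ times a Bessel function of $ks$. We assume $4\mu\leq k_-$ and put $s_0=\mu R/(4k_+)$. Uniformly in $k$, we have
\begin{align}\label{f bd}
\|f\|_{H^3(J)}\lesssim
\begin{cases}
|J|^{1/2}&\text{if }J\subset[0,R/2],\\
R^{1/2}&\text{if }J\subset[0,R-s_0],\\
R^{1/2}\e^{-k_+s_0/2}&\text{if }J=[R-s_0-1,R-s_0].
\end{cases}
\end{align}
To see this, let $P=f'^2+Qf^2$. On $[0,R/2]$ we have $Q\asymp1$ and $|P'|\leq|Q'|P/Q$, so $P\asymp1$. The identity $\partial_s(sP-f\partial_sf)=2k^2f^2$ then gives $\int_0^Rf^2\lesssim R$. For $s\leq2s_0$ we have $Q\leq-3k_+^2$, so $|f(t-t')|\geq|f(t)|\cosh(k_+t')$ for $t'\geq0$ as long as we stay in this region. The derivatives are controlled by \eqref{bessel}, since $Q$ and $Q'$ are bounded for $s\geq s_0$.

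Let $\zeta$ be a smooth step, equal to $0$ on $(-\infty,1/3]$ and to $1$ on $[2/3,\infty)$. Define
\begin{gather*}
\phi(t,y)=\phi_{w(t)}(y),\qquad\chi(t,y)=2\kappa^{-1}w'(t)\chi_{w(t)}(y),\\
\Phi_k=\zeta(t)\zeta(s-s_0)\,(f\phi+f'\chi),\qquad g_k=2\zeta'f'+\zeta''f,\\
U(t,y)=\one_{[1,R-s_0]}(t)\,\kappa\,v_{w(t),M(t)}(y),\qquad M(t)=(\log\bar t)^\gamma .
\end{gather*}
On the support of $U$ we have $\kappa\leq4$ for $t\leq R/2$, and $\kappa\lesssim_{r_1}1$ otherwise. By \eqref{mode bd} and \eqref{w bd}, $|U|\lesssim\kappa\,\bar t^{-1}(\log\bar t)^{1+2\gamma}$. As $2\gamma<\delta$, it follows that
\begin{align}\label{U bd}
\sup|U|/\Omega_\delta(\bar t)\ \text{ is arbitrarily small if $r_1$ and then $R$ are large.}
\end{align}

\begin{lemma}\label{lem guide}
Let $q(t,y)$ be independent of $k$, with $|q|\lesssim\bar t^{-2}+s^{-2}$. Then
\begin{align*}
(-\partial_t^2-\kappa\partial_y^2+U+q-k^2)\Phi_k=-g_k(t)\phi_\ell(y)+\sum_{j=0}^2f_k^{(j)}(t)e_j(t,y),
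\end{align*}
where the $e_j$ are independent of $k$ and supported in \eqref{contain}. There are a partition of $[0,R-s_0]$ into intervals $J$ of length at least one and numbers $n_J$, both uniform in $q$, such that $\|e_j\|_{L^2(J\times\R)}\leq n_J$ and
\begin{align}\label{sum nJ}
\limsup_{R\to\infty}\sum_Jn_J\sup_{k\in K}\|f_k\|_{H^3(J)}\lesssim(\log r_1)^{-\gamma}.
\end{align}
\end{lemma}

\begin{proof}
By \eqref{mode eq}, $\kappa(-\partial_y^2+v_w-\mu^2)\chi=2\partial_t\phi$. Together with \eqref{bessel} this gives the exact identity
\begin{multline}\label{exact}
\big(-\partial_t^2+\kappa(-\partial_y^2+v_w)-k^2\big)(f\phi+f'\chi)\\
=-f\,(\partial_t^2\phi+\mu^2\kappa'\chi)-f'\,\partial_t^2\chi-2f''\,\partial_t\chi .
\end{multline}
The other errors are $(U-\kappa v_w+q)\Phi_k$ and the commutators with the two cutoffs. All of them have the required form. On $[0,1]$ we have $\phi=\phi_\ell$ and $\chi=0$, so the commutator with $\zeta(t)$ is $-g_k\phi_\ell$. We estimate the rest in four ranges.

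On $J=[0,1]$ the right side of \eqref{exact} vanishes and $U=0$. Since $\|v_\ell\phi_\ell\|\lesssim\ell^{-2}$, this interval contributes $\mathcal O(\ell^{-2})$ to the sum in \eqref{sum nJ}.

On $[1,R/2]$ we have $\kappa\asymp1$ and $|\kappa^{(n)}|\lesssim_n\bar t^{-n}$. By \eqref{mode bd} and \eqref{w bd}, with norms in $L^2(\rd y)$,
\begin{align*}
\|\partial_t^n\phi\|\lesssim_n\bar t^{-n},\qquad\|\partial_t^n\chi\|\lesssim_n\bar t^{-n}(\log\bar t)^{-1-\gamma}.
\end{align*}
Using also \eqref{trunc} with $n\gamma\geq2+2\gamma$, we obtain
\begin{align}\label{ej bd}
\|e_j(t,\cdot)\|\lesssim\bar t^{-1}(\log\bar t)^{-1-\gamma}.
\end{align}
Split $[1,R/2]$ into intervals on which $\bar t$ increases by a factor between $2$ and $4$. By \eqref{f bd} their total contribution is
\begin{align*}
\lesssim\sum_{m\geq0}\big(\log(2^mr_1)\big)^{-1-\gamma}\lesssim(\log r_1)^{-\gamma}.
\end{align*}

On $J=[R/2,R-s_0-1]$ we have $s\asymp_{r_1}R$, so \eqref{ej bd} holds with a constant depending on $r_1$. By \eqref{f bd} the contribution is $\lesssim_{r_1}(\log R)^{-1-\gamma}$.

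On the last unit interval $n_J\lesssim_{r_1}1$, and $f$ is exponentially small in $R$.
\end{proof}

\subsection{Proof of Proposition \ref{prop mirror}}
Write $x=(x_1,x')$ with $x_1=r\cos\vartheta$ and $\varrho=|x'|=r\sin\vartheta$. There is a real orthonormal basis of spherical harmonics of the form
\begin{align*}
Y=(\sin\vartheta)^{-\frac{d-2}2}p(\vartheta)Z(x'/\varrho).
\end{align*}
Here $p$ is continuous on $[0,\pi]$ and $Z$ is a normalized spherical harmonic on $\mathbb S^{d-2}$. For $d=2$, $Z$ is the even or the odd function on $\{\pm1\}$. We identify a function $\Phi$ on the half-plane $\{(x_1,\varrho):\varrho>0\}$ with $\varrho^{-(d-2)/2}\Phi Z$ on $\R^d$. This is an isometry of $L^2$ spaces. Away from the axis it turns $-\Delta$ into $-\Delta_{x_1,\varrho}+c_Z\varrho^{-2}$ for a constant $c_Z$, and $r^{-(d-1)/2}F(r)Y$ corresponds to $r^{-1/2}F(r)p(\vartheta)$.

\smallskip
\emph{Placing the guides.}
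Consider the angles $\vartheta_i=2i\theta$ in $[\eps,\pi-\eps]$. Let $(s_i,\alpha_i)$ be polar coordinates about the point $(r_1+R)(\cos\vartheta_i,\sin\vartheta_i)$, with $\alpha_i=0$ in the direction of the origin. Put $t_i=R-s_i$ and $y_i=R\alpha_i$. The map $\Phi\mapsto\kappa^{1/4}\Phi(t_i,y_i)$ preserves $L^2$ norms, and
\begin{align*}
-\Delta_{x_1,\varrho}\,(\kappa^{1/4}\Phi)=\kappa^{1/4}\big(-\partial_t^2-\kappa\partial_y^2-\tfrac14s^{-2}\big)\Phi .
\end{align*}
The point with coordinates $(t,y)$ has component $r_1+R-s\cos\alpha\in[\bar t,\bar t+y^2/(2R)]$ along the ray $\vartheta=\vartheta_i$. Its component across the ray is $s\sin\alpha$, of modulus at most $|y|$. So the region \eqref{contain} lies in the sector $|\vartheta-\vartheta_i|<\theta$, and $\bar t\leq r\leq2\bar t$ there. In particular, different guides are disjoint, and $q=c_Z\varrho^{-2}-\frac14s^{-2}$ is admissible in Lemma \ref{lem guide}. We set
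\begin{align*}
W=\sum_iU(t_i,y_i).
\end{align*}
This potential is compactly supported in $r\geq r_1+1$ and does not depend on $Y$ or $k$. By \eqref{U bd} we can arrange $|W|\leq\frac\eps2\Omega_\delta(r)$.

\smallskip
\emph{The standing wave.}
Let $F$ solve the free radial equation $-F''+c_Yr^{-2}F=k^2F$ associated with $Y$, with $F(r_1)=f_k(0)$ and $F'(r_1)=f_k'(0)$. Since $r^{-2}$ is integrable at infinity, Gronwall's inequality for $k^2F^2+F'^2$ gives $F(\rho)^2+F'(\rho)^2\geq1/C$. With $c_i=(2\theta)^{1/2}p(\vartheta_i)$, so that $\sum c_i^2\leq C$, define
\begin{align*}
\Psi_{Y,k}=\big(1-\zeta(r-r_1)\big)r^{-1/2}F(r)p(\vartheta)+\sum_ic_i\kappa^{1/4}\Phi_k(t_i,y_i).
\end{align*}
Put $G_k=2\zeta'F'(r_1+\cdot)+\zeta''F(r_1+\cdot)$. By Lemma \ref{lem guide},
\begin{multline}\label{total error}
e_{Y,k}=r^{-1/2}G_k(r-r_1)p(\vartheta)-\sum_ic_i\kappa^{1/4}g_k(t_i)\phi_\ell(y_i)\\
+\sum_{j=0}^2\sum_ic_i\kappa^{1/4}f_k^{(j)}(t_i)\,e_j^{i}(t_i,y_i),
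\end{multline}
where $e^i_j$ are the errors of the $i$th guide. Below, $o(1)$ denotes a quantity that is as small as we like if $r_1$ and then $R$ are large.

To the second line of \eqref{total error} we apply Lemma \ref{lem norm}, for each $j$ and each $J$, with $\tau=t_i$ on the $i$th guide. Since the guides are disjoint, the corresponding function $e$ has norm at most $Cn_J$. By \eqref{sum nJ} the second line has $\|\cdot\|_*$ norm $o(1)$.

\smallskip
\emph{The entrance.}
The first line of \eqref{total error} is supported in the shell $r_1\leq r\leq r_1+1$. In the $i$th sector of this shell, for a suitable orientation of $\alpha_i$,
\begin{align*}
t_i=r-r_1+o(1),\qquad y_i=r_1(\vartheta-\vartheta_i)(1+o(1)).
\end{align*}
This holds uniformly in $i$ because $\ell^2/r_1\to0$. On that sector let $\tau=t_i$ and $\Xi=c_i\kappa^{1/4}\phi_\ell(y_i)$. On the rest of the shell let $\tau=r-r_1$ and $\Xi=0$. The first line of \eqref{total error} equals
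\begin{multline*}
(G_k-g_k)(r-r_1)\,r^{-1/2}p+\big(g_k(r-r_1)-g_k(\tau)\big)\,\Xi\\
+g_k(r-r_1)\,(r^{-1/2}p-\Xi).
\end{multline*}
We have $\|g_k\|_{H^1}\leq C$. Also $\|G_k-g_k\|_{H^1}=o(1)$, because on $[0,1]$ the functions $F(r_1+\cdot)$ and $f_k$ have the same Cauchy data and solve equations whose coefficients differ by $\mathcal O(\mu^2+r_1^{-2})$.

By the last part of Lemma \ref{lem mode}, $c_i\phi_\ell$ is within $L^2$ distance $(2\eps)^{1/2}|c_i|$ of $r_1^{-1/2}p(\vartheta_i)\one_{|y|<\theta r_1}$. The function $p$ is uniformly continuous, and the angles not covered by a sector have measure at most $4\eps$. Hence, in $L^2$ of the shell,
\begin{align*}
\|r^{-1/2}p-\Xi\|\leq C\eps^{1/2}+o(1).
\end{align*}
Lemma \ref{lem norm} now gives $\|e_Y\|_*\leq C\eps^{1/2}+o(1)$ for each of the finitely many $Y$.

\smallskip
Finally, fix $r_1>\rho+2$ and $R$, and replace $W$ by a mollification $\widetilde W$. The additional error $(\widetilde W-W)\Psi_{Y,k}$ is a finite sum of terms of the first type in Lemma \ref{lem norm}, in which $\|e\|\to0$ as the mollification parameter tends to zero. \qed

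\section{Propagation bounds}\label{sec prop}

In this section $H=H_V$, where $V$ is bounded and real with $A<\infty$. For $\psi$ in the positive spectral subspace of $H$ we consider $u(t)=\e^{-\I t\sqrt H}\psi$, which solves $\partial_t^2u-\Delta u+Vu=0$. We first show that any polynomial rate of concentration near the light cone implies absolute continuity.

\begin{lemma}\label{lem ac}
Suppose that for some $\gamma>0$,
\begin{align}\label{cone}
\|\one_{|r-t|\geq t/10}\,u(t)\|\lesssim t^{-\gamma}\qquad(t\geq1).
\end{align}
Then the spectral measure of $\psi$ is absolutely continuous.
\end{lemma}

\begin{proof}
Let $\nu$ be the spectral measure of $\psi$ for $\sqrt H$. Take a real $\chi\in C_0^\infty((1,4))$ with $\sum_{j\in\Z}\chi(2^{-j}t)=1$ for $t>0$, and put
\begin{align*}
\nu_T(k)=\frac1{2\pi}\int\chi(t/T)\e^{\I tk}\langle\psi,u(t)\rangle\rd t.
\end{align*}
As distributions, $\nu=\nu*\varphi+2\re\sum_{j\geq0}\nu_{2^j}$ with a Schwartz function $\varphi$. It therefore suffices to prove $\|\nu_T\|_{L^1}\lesssim T^{-\gamma}$.

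By unitarity $\nu_T=\mathcal N(u,u)$, where
\begin{align*}
\mathcal N(f,g)(k)=\frac1{2\pi T}\int_T^{2T}\!\!\int_{2T}^{6T}\chi\Big(\frac{t''-t'}T\Big)\e^{\I(t''-t')k}\langle f(t'),g(t'')\rangle\rd t''\rd t'.
\end{align*}
Write $\chi$ as a Fourier integral and apply the Cauchy--Schwarz inequality and Plancherel's theorem. This gives
\begin{align*}
\|\mathcal N(f,g)\|_{L^1}\lesssim\sup_{T\leq t\leq2T}\|f(t)\|\sup_{2T\leq t\leq6T}\|g(t)\|.
\end{align*}
Now split $u=u_0+u_1$, where $u_1$ is the function in \eqref{cone}. On the support of the integrand $t''\geq\frac32t'$, so $u_0(t')$ and $u_0(t'')$ have disjoint supports. Hence $\nu_T=\mathcal N(u_1,u)+\mathcal N(u_0,u_1)$, and the bound follows.
\end{proof}

We use the standard fact \cite{GK} that for $g\in C_0^\infty(\R)$, unit cubes $Q,Q'$ and all $n$,
\begin{align}\label{kernel}
\|\one_Q\,g(H)\one_{Q'}\|\lesssim_{g,n}(1+\dist(Q,Q'))^{-n}.
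\end{align}
It allows us to commute $g(H)$ with slowly varying weights.

\begin{lemma}\label{lem comm}
Let $\Lambda\geq1$, and let $m>0$ satisfy $m(x)/m(y)\leq(1+|x-y|/\Lambda)^{C_0}$ for all $x,y$. Then $\|m\,g(H)m^{-1}-g(H)\|\lesssim_{g,C_0}\Lambda^{-1}$ for $g\in C_0^\infty(\R)$.
\end{lemma}

\begin{proof}
On each unit cube, $m$ is constant up to a factor $1+\mathcal O(\Lambda^{-1})$. By \eqref{kernel}, the block of the operator in question between $Q$ and $Q'$ has norm $\lesssim\Lambda^{-1}(1+\dist(Q,Q'))^{C_0+1-n}$. Apply Schur's test.
\end{proof}

\begin{prop}\label{prop cone}
Let $k>A$, and assume that $k^2$ is not an eigenvalue of $H$. There are an open interval $I\ni k^2$ and $\gamma>0$ such that \eqref{cone} holds for $\psi=f(H)\psi_0$ whenever $f\in C_0^\infty(I)$ and $\psi_0\in L^2$ has compact support.
\end{prop}

\begin{proof}
Fix $\beta$ with $A^2/(2k^2)<\beta<1/2$, and let $\eps>0$ be small. The constants $C$ below depend only on $d$, $k$ and $V$. By \eqref{kernel} and the equation, $u$, $\partial_tu$, $\partial_t^2u$ and $\Delta u$ lie in every polynomially weighted $L^2$ space, locally uniformly in $t$. This justifies the integrations by parts.

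\smallskip
\emph{Step 1: the weights.}
For a large constant $\Lambda$ and $t\geq\Lambda$ put
\begin{align*}
\tau=t-r,\qquad\sigma=t+r,\qquad h=(\tau^2+\Lambda^2)^{1/2},\qquad w=\sigma^{-\beta}(\tau+h)^{-1/2}.
\end{align*}
Then $\Lambda\leq h\leq2\sigma$. Regarding $w$ as a function of $\tau$ and $\sigma$, we have
\begin{align}\label{w der}
\partial_\tau w=-\frac w{2h},\qquad\partial_\sigma w=-\frac{\beta w}\sigma .
\end{align}
Each of $\sigma$, $h$ and $\tau+h$ satisfies the hypothesis of Lemma \ref{lem comm} with $C_0=2$. Hence so do the weights $(wh)^{1/2}$ and $(wh/\sigma)^{1/2}$, with an absolute $C_0$.

Write $rV=q_1+q_2$, where $|q_1|\leq A+\eps$ and $q_2$ is bounded with compact support. Both $q_2$ and $|V|^{1/2}$ are compact relative to $H$, and $k^2$ is not an eigenvalue. So there is $g\in C_0^\infty((0,\infty))$ with $0\leq g\leq1$, equal to $1$ on an open interval $I\ni k^2$, such that
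\begin{align*}
\|(\sqrt H-k)g(H)\|+\|q_2\,g(H)\|+\||V|^{1/2}g(H)\|\leq\eps .
\end{align*}
We have $u=g(H)u$ and $\partial_tu+\I ku=-\I(\sqrt H-k)g(H)u$. By Lemma \ref{lem comm} we can now choose $\Lambda\geq1/\eps$ so large that, for either of the two weights $m$ and all $t\geq\Lambda$,
\begin{align}\label{loc}
\|m(\partial_tu+\I ku)\|+\|q_2\,mu\|+\||V|^{1/2}mu\|\leq2\eps\|mu\| .
\end{align}

\smallskip
\emph{Step 2: the multiplier identity.}
Let $\Box=\partial_t^2-\Delta$, $L_\pm=\partial_t\pm\partial_r$ and
\begin{align*}
e=\tfrac12(|\partial_tu|^2+|\nabla u|^2),\qquad\Theta=|\nabla u|^2-|\partial_ru|^2,\qquad N_\pm=|L_\pm u|^2+\Theta.
\end{align*}
For $Z=\partial_t$, and for the scaling field $Z=S:=t\partial_t+x\cdot\nabla+\frac{d-1}2$, one has
\begin{align*}
\re(\Box u\,\overline{Zu})=\partial_tP^0-\operatorname{div}P .
\end{align*}
For $Z=\partial_t$ the current is $P^0=e$, $P=\re(\overline{\partial_tu}\nabla u)$, and its radial part $P_r=P\cdot x/r$ satisfies $P^0\pm P_r=\frac12N_\pm$. For $Z=S$ the current is
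\begin{align*}
P^0&=te+\re\big(\overline{\partial_tu}\,(x\cdot\nabla u+\tfrac{d-1}2u)\big),\\
P&=\re(\overline{Su}\,\nabla u)+\tfrac x2(|\partial_tu|^2-|\nabla u|^2),
\end{align*}
and
\begin{align*}
P^0+P_r&=\tfrac\tau2N_++r|L_+u|^2+\tfrac{d-1}2\re(\bar uL_+u),\\
P^0-P_r&=\tfrac\tau2N_-+r\Theta+\tfrac{d-1}2\re(\bar uL_-u).
\end{align*}
In both cases, for a weight $\omega(\tau,\sigma)$,
\begin{align*}
\re\int\omega\,\Box u\,\overline{Zu}=\frac{\mathrm d}{\mathrm dt}\int\omega P^0-\int\big(\partial_\tau\omega\,(P^0+P_r)+\partial_\sigma\omega\,(P^0-P_r)\big).
\end{align*}
We apply this to the two parts of the multiplier
\begin{align*}
w\,Su+w(h-\tau)\,\partial_tu=w\big(h\,\partial_tu+rL_+u+\tfrac{d-1}2u\big).
\end{align*}
Then we insert $\Box u=-Vu$ and write $2V\re(\bar u\,\partial_tu)=\partial_t(V|u|^2)$. Using \eqref{w der}, we find that the energy
\begin{align*}
\mathcal E(t)=\int w\Big(he+\frac h2V|u|^2+\frac r2N_++\frac{d-1}2\re(\bar u\,\partial_tu)\Big)\rd x
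\end{align*}
satisfies
\begin{align}\label{identity}
\mathcal E'=-\int w\,\mathcal B-\re\int w\,rV\,\bar uL_+u+\frac12\int\big(\partial_t(wh)-(d-1)w\big)V|u|^2 ,
\end{align}
where
\begin{multline*}
\mathcal B=\Big(\frac34-\frac\tau{2h}\Big)N_++\frac r{2h}|L_+u|^2+\frac{\beta h}{2\sigma}N_-+\frac{\beta r}\sigma\Theta\\
+\frac{d-1}2\re\Big(\bar u\Big(\frac{L_+u}{2h}+\frac{\beta L_-u}\sigma\Big)\Big).
\end{multline*}

\smallskip
\emph{Step 3: the energy decreases.}
Let $m=(wh/\sigma)^{1/2}$ and
\begin{align*}
v=mu,\qquad p=\frac\sigma h\,mL_+u,\qquad n=mL_-u,\qquad X=\|p\|^2+\|n\|^2 .
\end{align*}
Since $2m\,\partial_tu=\frac h\sigma p+n$, the bound \eqref{loc} gives
\begin{align}\label{v approx}
\Big\|v-\frac\I{2k}\Big(\frac h\sigma p+n\Big)\Big\|\leq C\eps\|v\|,\qquad\text{and hence}\qquad\|v\|^2\leq CX .
\end{align}
We estimate the three terms in \eqref{identity}.

The coefficient of $\Theta$ in $\mathcal B$ is nonnegative. The coefficient of $|L_+u|^2$ is $(3h-2\tau+2r)/(4h)\geq\sigma/(4h)$. The last term of $w\mathcal B$ is at most $Ch^{-1}|v|(|p|+|n|)$ in modulus. Therefore
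\begin{align*}
\int w\,\mathcal B\geq\frac14\|p\|^2+\frac\beta2\|n\|^2-C\eps X .
\end{align*}

For the second term, note that $w\,\bar uL_+u=\bar vp$. By \eqref{loc} the contribution of $q_2$ is at most $C\eps X$. In the contribution of $q_1$ we substitute \eqref{v approx}. The resulting multiple of $|p|^2$ is purely imaginary, because $q_1$ is real, and drops out. Thus
\begin{align*}
\Big|\re\int w\,rV\,\bar uL_+u\Big|\leq\frac A{2k}\|p\|\|n\|+C\eps X .
\end{align*}

For the third term we use $|\partial_t(wh)|\leq Cw$ and $\sigma\leq h+2r$. These give
\begin{align*}
w|V||u|^2=\frac\sigma h|V||v|^2\leq\Big(|V|+\frac C\Lambda\Big)|v|^2,
\end{align*}
so this term is at most $C\eps X$ by \eqref{loc}.

Altogether,
\begin{align*}
\mathcal E'\leq-\frac14\|p\|^2+\frac A{2k}\|p\|\|n\|-\frac\beta2\|n\|^2+C\eps X .
\end{align*}
The quadratic form on the right is negative definite because $A^2<2\beta k^2$. Hence $\mathcal E'\leq0$ for $t\geq\Lambda$ if $\eps$ is small enough.

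\smallskip
\emph{Step 4: conclusion.}
Apply \eqref{loc} with the weight $(wh)^{1/2}$, and use $w\leq wh/\Lambda$ and $N_+\geq0$. For small $\eps$ this gives
\begin{align*}
\frac{k^2}4\int wh|u(t)|^2\leq\mathcal E(t)\leq\mathcal E(\Lambda)\qquad(t\geq\Lambda).
\end{align*}
We have $wh\geq\sigma^{-\beta}(h/2)^{1/2}$. Where $|\tau|\geq t/10$ we also have $\sigma\leq21h$, so that $wh\gtrsim t^{1/2-\beta}$ there. This proves \eqref{cone} with $\gamma=\frac14-\frac\beta2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm pos}}
Let $k>A$. By Kato's theorem \cite{Ka59}, $k^2$ is not an eigenvalue, so Proposition \ref{prop cone} applies. The vectors $f(H)\psi_0$ considered there span a dense subspace of the range of $\one_I(H)$. By Lemma \ref{lem ac}, the spectrum in $I$ is purely absolutely continuous. These intervals cover $(A^2,\infty)$. Since $V$ tends to zero at infinity, the essential spectrum is $[0,\infty)$, and the second claim follows. \qed

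\end{document}
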